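\documentclass[11pt]{article}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}

\usepackage{amsmath,amssymb}
\usepackage[left=1.1in, right=1.1in, top=0.8in, bottom=0.99in]{geometry}

\def\proof{\noindent{\em Proof: }}
\def\qed{\hfill$\Box$\medskip}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}

\begin{document}
\begin{titlepage}
\title{A Nearly Optimal Crossing Lemma for Jordan Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two curves {\em touch} if they meet in a single point and do not cross there. Pach, Rubin and Tardos conjectured that $n$ Jordan curves in general position with $dn$ touching pairs determine $\Omega(dn\log d)$ intersection points, and they proved the bound $\Omega(dn(\log\log d)^{1/504})$. We prove the bound $\Omega(dn\log d/\log\log d)$ for arbitrary curves. This is within a factor of $O(\log\log d)$ of the best possible. For $x$-monotone curves, and hence for convex curves, we prove the conjectured bound itself.
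\smallskip

As a consequence, $n$ pairwise intersecting closed curves in general position determine at least $(1-O(\log\log n/\log n))n^2$ intersection points, which sharpens the known solution of the Richter--Thomassen conjecture.
\end{abstract}
\end{titlepage}

\section{Introduction}

\subsection{Preliminaries}

\noindent{\bf Crossings and touchings.}
By the Crossing Lemma \cite{ACNS,L}, a graph with many more edges than vertices cannot be drawn in the plane without many more crossings than edges. Pach, Rubin and Tardos \cite{PRT18} found a similar phenomenon for curves: a superlinear number of touching pairs forces a much larger number of intersection points. We study how much larger this number has to be.

A {\em curve} is a Jordan arc or a closed Jordan curve in the plane. All families of curves are finite and in {\em general position}: any two members have finitely many common points, and no point lies on three members. Two curves {\em touch} if they have exactly one common point and do not cross at it. This point is called a {\em touching}. We write $X$ for the set of all intersection points of a family and $T\subseteq X$ for the set of its touchings. The symbol $\log$ stands for the binary logarithm, and all implied constants are absolute.

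\medskip
\noindent{\bf The Richter--Thomassen conjecture.}
Richter and Thomassen \cite{RiT95} conjectured that $n$ pairwise intersecting closed curves satisfy $|X|\ge(1-o(1))n^2$. After partial results by Salazar \cite{Sa99}, Mubayi \cite{Mu02}, and Pach, Rubin and Tardos \cite{PRT15}, the conjecture was settled in \cite{PRT18}. There it was shown that such families satisfy $|X|/|T|=\Omega((\log\log n)^{1/12})$, and that any $n$ curves satisfy
\begin{equation}\label{old}
\frac{|X|}{|T|}=\Omega\left(\left(\log\log\frac{|T|}{n}\right)^{1/504}\right)
\end{equation}
when $|T|/n$ is large. The same paper proposes a far stronger estimate.

\begin{conjecture}[\cite{PRT18}]\label{conj}
Every family of $n$ Jordan arcs in general position satisfies $|X|/|T|=\Omega(\log(|T|/n))$.
\end{conjecture}

No more than this can be true. Fox, Frati, Pach and Pinchasi \cite{FFPP10} constructed $2d$ curves with $d^2$ touchings and $O(d^2\log d)$ intersection points, and one can take disjoint copies of their example. Their curves are {\em $x$-monotone}, that is, they meet each vertical line at most once.

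\medskip
\noindent{\bf Restricted families.}
To our knowledge, (\ref{old}) has not been improved for arbitrary curves. Better bounds are known under additional assumptions. A logarithmic lower bound was proved in \cite{FFPP10} for touchings between two families of $x$-monotone curves, one lying entirely below the other. For graphs of continuous functions defined on the whole line, \cite{PRT15} gives
$$\frac{|X|}{|T|}=\Omega\left(\sqrt{\frac{\log(|T|/n)}{\log\log(|T|/n)}}\right).$$
That paper obtains the same bound for $x$-monotone arcs with nearly quadratically many touchings, and for pairwise intersecting closed curves with a complete bipartite pattern of touchings. If any two curves meet a bounded number of times, the gap between $|X|$ and $|T|$ is polynomial in $|T|/n$ \cite{Be19}. See \cite{AK26} for recent results on curves that meet pairwise at most once, and \cite{PT19} for the analogous problem of counting crossing {\em pairs}.

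\subsection{Our results}

Our main result replaces (\ref{old}) by a nearly logarithmic bound, with no restriction on the curves.

\begin{theorem}\label{main}
Every family of $n$ curves in general position with $|T|\ge4n$ satisfies
$$\frac{|X|}{|T|}=\Omega\left(\frac{\log(|T|/n)}{\log\log(|T|/n)}\right).$$
\end{theorem}

This falls short of Conjecture~\ref{conj} by the factor $\log\log(|T|/n)$, which we have not been able to remove in general. We can remove it for $x$-monotone curves. By the construction mentioned above, the resulting bound is tight for every order of magnitude of $|T|/n$.

\begin{theorem}\label{monotone}
Every family of $n$ $x$-monotone arcs in general position with $|T|\ge2n$ satisfies
$$\frac{|X|}{|T|}=\Omega\left(\log\frac{|T|}{n}\right).$$
\end{theorem}

It follows that Conjecture~\ref{conj} holds for all curves that consist of a bounded number of $x$-monotone arcs. Indeed, splitting such curves into their monotone parts produces $O(n)$ arcs and loses only $O(n)$ touchings. After a generic rotation, this applies to convex curves.

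For pairwise intersecting curves we obtain the following.

\begin{theorem}\label{pairwise}
Every family of $n\ge4$ pairwise intersecting curves in general position satisfies $|T|=O(|X|\log\log n/\log n)$. If the curves are closed, then
$$|X|\ge\left(1-O\left(\frac{\log\log n}{\log n}\right)\right)n^2.$$
For convex curves, both statements hold without the factor $\log\log n$.
\end{theorem}

\noindent{\em Proof of Theorem~\ref{pairwise} (using Theorems~\ref{main} and~\ref{monotone}):}
We may assume that $n$ is large. If $|T|\le n^{3/2}$, the first statement follows from $|X|\ge\binom n2$. Otherwise $\sqrt n\le|T|/n\le n$, and it follows from Theorem~\ref{main}. Two closed curves that intersect but do not touch have at least two common points. Hence $|X|+|T|\ge n(n-1)$ for closed curves, and the first statement implies the second. For convex curves, use Theorem~\ref{monotone} instead of Theorem~\ref{main}.
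\qed

\subsection{Organization and overview}

Theorem~\ref{main} is proved in Section~\ref{Sec:Main}. We repeatedly cut the curves into shorter pieces and keep track of the number of {\em pairs} of pieces that intersect. This number never exceeds $|X|$, and we show that each round of cutting raises it by $\Omega(|T|)$. The key step, Lemma~\ref{lens}, finds a separate lens for each of a constant fraction of the touchings. The fraction does not depend on $|X|/|T|$.

Theorem~\ref{monotone} is proved in Section~\ref{Sec:Monotone}. Ordering the touchings from left to right reduces it to an inequality for graphs with linearly ordered edges. We prove this inequality by a charging scheme in which the charges received at different scales telescope.

Several ingredients come from earlier work. The random red--blue coloring, and the observation that curves touching the same two curves are forced to cross, are used in \cite{PRT15}. Sorting lenses by their length, passing to dense subfamilies by means of separators, and choosing random ground curves all appear in \cite{PRT18}. Cutting curves in order to destroy lenses goes back to Tamaki and Tokuyama \cite{TT98}. Our sampling argument is in the manner of Clarkson and Shor \cite{CS89}, and dyadic blocks of ordered lists were used by Marcus and Tardos \cite{MaT06}. The error term in Lemma~\ref{lens} is related to the $O(n^{3/2})$ bound of Ackerman and Keszegh \cite{AK26} for touchings among grounded curves that meet pairwise at most once.

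\section{Proof of Theorem \ref{main}}\label{Sec:Main}

To {\em cut} a curve is to delete from it a short open subarc that contains no intersection point. The resulting arcs are called {\em pieces}. Cutting does not change $X$, and touchings remain touchings. We cut every closed curve once, so that all curves are arcs. By redrawing the plane graph that they form, we may assume in the proof of Theorem~\ref{main} that the arcs are polygonal.

As in \cite{PRT18}, a {\em lens} is a subarc of a curve $u$ between two points of $u\cap v$ that are consecutive along $u$, where $v$ is another curve. By general position, the lens determines both $u$ and $v$. Its {\em length} is the number of points of $X$ in its interior.

Informally, one round of the argument goes as follows. We group the arcs into small dense clusters (Section~\ref{Sub:Cluster}) and turn most of each cluster into chords of topological discs (Section~\ref{Sub:Ground}). Among chords, there are at least about as many lenses as touchings (Section~\ref{Sub:Lens}). Applying this to a random sample, we see that many of the lenses are long, so that a few cuts suffice to separate their endpoints (Section~\ref{Sub:Round}). In Section~\ref{Sub:Wrap} we iterate the round. The proof of one topological claim is postponed to Section~\ref{Sub:Order}.

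\subsection{Clusters}\label{Sub:Cluster}

We use the following form of the planar separator theorem.

\begin{theorem}[Frederickson \cite{Fr87}]\label{division}
Let $H$ be a planar graph with $v$ vertices, and let $1\le r\le v$. The vertex set of $H$ can be covered by $O(v/r)$ sets, called regions, of $O(r)$ vertices each, so that the ends of every edge lie in a common region and every region has $O(\sqrt r)$ boundary vertices. Here a boundary vertex is a vertex that belongs to more than one region.
\end{theorem}

\begin{lemma}\label{cluster}
Consider $n$ arcs with set of intersection points $X$, and let $2\le k\le\sqrt{|X|}$ be an integer. We can make $O(|X|/k)$ cuts and select $O(|X|/k^2)$ pairwise disjoint families of pieces, called {\em clusters}, with the following properties.
\begin{itemize}
\item[(i)] Every cluster consists of $O(k)$ pieces, each containing at most $k$ points of $X$.
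\item[(ii)] All but $O(|X|/k+nk)$ points of $X$ are interior points of two pieces from the same cluster.
\end{itemize}
\end{lemma}

\proof
Orient the arcs. Join two points of $X$ if they are consecutive along some arc, and apply Theorem~\ref{division} to this planar graph with $r=k^2$. There are $O(|X|/k)$ boundary vertices. Cut the arcs just before and just after each of them.

Call a resulting piece a {\em stretch} if it contains a point of $X$ but no boundary vertex. A non-boundary vertex belongs to a single region, which contains all of its neighbors. Hence all points of $X$ on a stretch lie in one region, and we assign the stretch to that region. The two stretches through a non-boundary vertex are assigned to the same region.

Cut every stretch after every $k$th point of $X$. It falls into {\em full} pieces with exactly $k$ points, and at most one {\em remainder} with between $1$ and $k-1$ points. Discard the remainders of those stretches that begin at the starting point of an original arc. The cluster of a region consists of the full pieces and the undiscarded remainders of its stretches.

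A region has $O(k^2)$ vertices, so it has $O(k)$ full pieces. Each of its undiscarded remainders comes from a stretch immediately preceded by a boundary vertex of the region, so there are $O(k)$ of these as well. This proves (i). The only exceptions in (ii) are the boundary vertices, the at most $nk$ points on discarded remainders, and the $2n$ endpoints of the arcs.
\qed

\subsection{Ground curves}\label{Sub:Ground}

Let $\Omega$ be a closed topological disc, possibly on the sphere. A {\em chord} of $\Omega$ is an arc in $\Omega$ that meets $\partial\Omega$ precisely in its two endpoints. A {\em chord family} is a family of chords of the same disc with pairwise distinct endpoints.

\begin{lemma}\label{ground}
Let $\B$ be a cluster from Lemma~\ref{cluster}, let $S$ be a set of touchings between its members, and let $1\le\beta\le k$. We can make $O(\beta k)$ cuts in the arcs of $\B$ and select pairwise disjoint chord families among the pieces, with $O(\beta k)$ members in total, so that all but $O(k^2/\beta+\beta k)$ points of $S$ are touchings between two chords of the same family.
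\end{lemma}

\proof
Put each arc of $\B$ into a set $R$ independently with probability $\beta/k$. Walk along an arc $u\in\B$ from one of its ends, and call the points of $S$ that we pass {\em exposed}, until we first reach a point of $S$ at which $u$ touches an arc of $R$. Different touchings on $u$ lie on different other arcs, so the walk exposes at most $k/\beta$ points in expectation. We do this for both ends of every arc. By Markov's inequality, we can fix $R$ so that $|R|=O(\beta)$ and $O(k^2/\beta)$ points are exposed.

Let $\B'$ consist of the arcs of $\B$ that belong to $R$ or meet an arc of $R$. Let $\C$ be a connected component of the intersection graph of $\B'$. The set $R\cap\C$ is dominating in $\C$, so it extends to a connected set of at most $3|R\cap\C|$ arcs of $\C$ (see \cite{DM82}). Indeed, as long as a dominating set is disconnected, two of its components are at distance at most $3$, and can be joined by adding at most two vertices. Call the arcs of this connected set the {\em ground curves} of $\C$. Over all components, there are $O(\beta)$ ground curves, and they contain $O(\beta k)$ points of $X$.

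The union of the ground curves of $\C$ is a connected plane graph. Removing a thin open neighborhood of it from the sphere therefore leaves a union of disjoint closed discs. Cut the other arcs of $\C$ where they enter or leave this neighborhood. Every portion of such an arc between two consecutive visits to the ground curves yields a chord of one of the discs. The chords obtained from $\C$ in one disc form a chord family. Altogether we make $O(\beta k)$ cuts and obtain $O(\beta k)$ chords.

Suppose that $t\in S$ is neither exposed nor on a ground curve. Then the two arcs through $t$ belong to the same component $\C$, and each of them meets the ground curves of $\C$ on both sides of $t$. Thus $t$ lies on two chords of the same family.
\qed

\subsection{Touchings force lenses}\label{Sub:Lens}

\begin{lemma}\label{lens}
Let $S$ be a set of touchings in a chord family with $N$ members. Then at least $|S|/16-2N^{3/2}$ lenses of the family contain a point of $S$ in their interior.
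\end{lemma}

We first fix the setting for the proof. Every chord divides the disc $\Omega$ into two closed discs, its {\em sides}. For each side of each chord, mark a point of $\partial\Omega$ that belongs to this side. The marked points are chosen to be distinct from one another and from the endpoints of the chords. Order $\partial\Omega$ linearly, starting from a generic point.

For every chord $u$, choose a side $D(u)$ and a color, red or blue, uniformly and independently at random. Let $z(u)$ be the marked point of $D(u)$. We {\em retain} a touching $t\in S$ if it lies on a red chord $a$ and a blue chord $b$ with
$$D(a)\cap D(b)=\{t\}\qquad\mbox{and}\qquad z(a)<z(b).$$
For two touching chords, one of the four choices of sides satisfies the first condition. Given the sides, one of the four colorings satisfies the remaining conditions. We can therefore fix the choices so that at least $|S|/16$ touchings are retained.

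The retained touchings are the edges of a bipartite graph $G$ on the chords. We write $ab$ for the touching of $a$ and $b$. Orient every red chord $u$ so that $D(u)$ is on its left, and every blue chord $u$ so that $D(u)$ is on its right.

Consider a sequence of touchings, each lying on exactly one of two given chords. A {\em run} is a maximal block of consecutive terms on the same chord. A run is {\em inner} if it is neither the first nor the last one.

\begin{claim}\label{order}
For any two chords $u,v$ of the same color with a common neighbor in $G$, the edges joining $u$ and $v$ to their common neighbors can be arranged in a sequence $\sigma(u,v)=\sigma(v,u)$, so that the following hold.
\begin{itemize}
\item[(i)] The terms of $\sigma(u,v)$ on $u$ appear in their order along $u$, and likewise for $v$.
\item[(ii)] If red chords $a,a'$ and blue chords $b,b'$ form a $4$-cycle in $G$, then its four edges appear in the same order in $\sigma(a,a')$ and in $\sigma(b,b')$.
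\item[(iii)] The total number of inner runs in all the sequences is at most the number of lenses that contain a retained touching in their interior.
\end{itemize}
\end{claim}

This claim is proved in Section~\ref{Sub:Order}. By (ii), the edges of every $4$-cycle have a well-defined order. Call an edge of $G$ {\em good} if, in at least one of the sequences, it is the term immediately preceding an inner run.

\begin{claim}\label{first}
The first edge of every $4$-cycle of $G$ is good.
\end{claim}

\proof
Let $e=ab$ be the first edge of some $4$-cycle, with $a$ red and $b$ blue. Call a pair $(a',b')$ {\em admissible} if $a,a',b,b'$ form a $4$-cycle in which $e$ precedes both $a'b$ and $ab'$. Choose an admissible pair for which $a'b$ is as early as possible along $b$ and, subject to this, $ab'$ is as early as possible along $a$.

Suppose first that $a'b$ precedes $ab'$ in this $4$-cycle. Then $e$, $a'b$, $ab'$ appear in this order in $\sigma(a,a')$. If the term following $e$ in this sequence were an edge $ab''$ on $a$, then $(a',b'')$ would be admissible. By Claim~\ref{order}(i), $ab''$ would be earlier than $ab'$ along $a$, contrary to our choice. So the term following $e$ lies on $a'$. It starts a run that ends before $ab'$, and this run is inner.

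Suppose next that $ab'$ precedes $a'b$. Then $e$, $ab'$, $a'b$ appear in this order in $\sigma(b,b')$. If the term following $e$ in this sequence were an edge $a''b$ on $b$, then $(a'',b')$ would be admissible, with $a''b$ earlier than $a'b$ along $b$. This is again impossible. So the term following $e$ lies on $b'$. It starts a run that ends before $a'b$, and this run is inner.
\qed

\noindent{\em Proof of Lemma~\ref{lens}:}
By Claim~\ref{first}, the edges that are not good form a graph with no $4$-cycle. We bound their number as in \cite{KST54}. If $m_b$ of them lie on the blue chord $b$, then $\sum_b\binom{m_b}{2}\le\binom N2$, and the Cauchy--Schwarz inequality gives $\sum_bm_b\le N+N^{3/2}\le2N^{3/2}$. Thus at least $|S|/16-2N^{3/2}$ edges are good. An inner run is immediately preceded by only one term, so there are at least this many inner runs. The lemma follows from Claim~\ref{order}(iii).
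\qed

\subsection{One round of cutting}\label{Sub:Round}

\begin{proposition}\label{round}
There is an absolute constant $C\ge1$ with the following property. Let $\A$ be a family of $n$ arcs with set of intersection points $X$, and let $T$ be any set of touchings of $\A$. Let $\beta\ge2$ and $k$ be integers with $\beta^6\le k\le\sqrt{|X|}$. Then we can make at most $C\beta^6|X|/k$ cuts so that the number of intersecting pairs of arcs increases by at least
$$\frac{|T|}{32}-C\left(\frac{|X|}{\beta}+nk\right).$$
\end{proposition}

\proof
Apply Lemma~\ref{cluster}. Then apply Lemma~\ref{ground} to each cluster and the touchings of $T$ between its members. This takes $O(\beta|X|/k)$ cuts. There are $O(|X|/k^2)$ clusters and $k\ge\beta^6$, so all but $O(|X|/\beta+nk)$ points of $T$ are now touchings within a chord family.

Fix a cluster. Let $N=O(\beta k)$ be the total number of its chords. Let $S$ be the set of points of $T$ that are touchings within its chord families, and let $\mathcal L$ be the set of lenses of these families. We have $|{\mathcal L}|=O(k^2)$, because the arcs of the cluster contain $O(k^2)$ points of $X$ and at most two lenses start at each point. Write $\ell(L)$ for the length of a lens $L$.

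Sample each chord independently with probability $q=\beta^5/k$, and let $N'$ be the number of sampled chords. A touching of $S$ survives with probability $q^2$. For a lens $L\in\mathcal L$ to appear in the sample with a surviving touching in its interior, both of its defining chords must be sampled, together with one of at most $\ell(L)$ other chords. Apply Lemma~\ref{lens} to the sample of each chord family, add the results, and take expectations. Since $x\mapsto x^{3/2}$ is superadditive, we get
$$\sum_{L\in\mathcal L}q^2\min\{1,q\ell(L)\}\ \ge\ \frac{q^2|S|}{16}-2E\left[(N')^{3/2}\right].$$
As $qN=O(\beta^6)$, we have
$$E\left[(N')^{3/2}\right]\le E\left[(N')^2\right]^{3/4}\le(q^2N^2+qN)^{3/4}=O(\beta^9).$$
Dividing by $q^2=\beta^{10}/k^2$ yields
\begin{equation}\label{sampled}
\sum_{L\in\mathcal L}\min\{1,q\ell(L)\}\ \ge\ \frac{|S|}{16}-O\left(\frac{k^2}{\beta}\right).
\end{equation}

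Call a lens of $\mathcal L$ {\em long} if its length is at least $s=\lceil k/\beta^6\rceil$. Every other lens contributes less than $1/\beta$ to the left-hand side of (\ref{sampled}). Hence $\mathcal L$ contains at least $|S|/16-O(k^2/\beta)$ long lenses. Summing over the clusters, we find at least
\begin{equation}\label{long}
\frac{|T|}{16}-O\left(\frac{|X|}{\beta}+nk\right)
\end{equation}
long lenses in total.

Finally, cut every arc after every $s$th point of $X$. This takes at most $2|X|/s\le2\beta^6|X|/k$ further cuts, and it cuts every long lens. If a chord $u$ carries $i\ge1$ long lenses formed with a chord $v$, then at least $i+1$ pieces of $u$ meet $v$. So the intersecting pair $\{u,v\}$ is replaced by at least $i+1$ intersecting pairs of pieces. The same holds with $u$ and $v$ exchanged, and no cut ever decreases the number of intersecting pairs. This number therefore grows by at least half of (\ref{long}).
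\qed

\subsection{Wrapping up the proof of Theorem \ref{main}}\label{Sub:Wrap}

Put
$$d=|T|/n,\qquad \alpha=|X|/|T|\ge1,\qquad \beta=\lceil128C\alpha\rceil,$$
where $C$ is the constant of Proposition~\ref{round}. Let $m$ be the largest integer, possibly negative, with $\beta^{8m+1}n\le|X|$. We show that $m\le64\alpha$.

We may assume that $m\ge1$. For $0\le j\le m$, put $k_j=\beta^{8(m-j)}$. Since $|T|\le n^2$, we have
$$k_0\le\frac{|X|}{\beta n}\le d\le\sqrt{|T|}\le\sqrt{|X|}.$$
Thus $\beta^6\le k_j\le\sqrt{|X|}$ for all $j<m$. Apply Proposition~\ref{round} successively with $k=k_0,\dots,k_{m-1}$, always with the original sets $X$ and $T$. Let $n_j$ be the number of arcs after $j$ rounds. We claim that
\begin{equation}\label{invariant}
n_jk_j\le|X|/\beta .
\end{equation}
For $j=0$ this holds by the choice of $m$. If it holds for $j$, then
$$n_{j+1}k_{j+1}\le\frac{n_jk_j+C\beta^6|X|}{\beta^8}\le\frac{(1+C)|X|}{\beta^2}\le\frac{|X|}{\beta}.$$

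By (\ref{invariant}), each round increases the number of intersecting pairs by at least
$$\frac{|T|}{32}-\frac{2C|X|}{\beta}\ge\frac{|T|}{64}.$$
Different pairs meet in different points, so there are never more than $|X|$ intersecting pairs. Hence $m|T|/64\le|X|$, that is, $m\le64\alpha$.

By the maximality of $m$, we have $d\le|X|/n<\beta^{8m+9}$. Therefore
$$\log d\le(512\alpha+9)\log\beta=O(\alpha\log(2\alpha)).$$
If $\alpha\ge\log d$, there is nothing to prove. Otherwise $\log(2\alpha)\le2\log\log d$, and we obtain $\alpha=\Omega(\log d/\log\log d)$.
\qed

The factor $\log\log d$ is lost because Proposition~\ref{round} determines the length of the lenses only up to a power of $\beta$. This forces us to shorten the arcs by such a power in every round.

\subsection{Proof of Claim \ref{order}}\label{Sub:Order}

By a {\em cap} we mean a side of some chord of $\Omega$, not necessarily a member of our family. We use the following standard consequence of the Jordan curve theorem.

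\medskip
\noindent$(*)$ {\em Let two caps have disjoint interiors. Orient their bounding chords so that the first cap is on the left of its chord and the second is on the right of its chord. Then the two chords visit their common points in the same order.}
\medskip

\noindent{\bf Defining the sequences.}
Let $u$ and $v$ be chords of the same color with a common neighbor. Let $J(u,v)\subset\partial\Omega$ be the interval between $z(u)$ and $z(v)$ in our linear order. For every common neighbor $w$, the point $z(w)$ lies outside $J(u,v)$, as it either precedes or follows both $z(u)$ and $z(v)$. The arc $D(w)\cap\partial\Omega$ contains $z(w)$ and avoids $z(u)$ and $z(v)$. Hence $D(w)$ is disjoint from $J(u,v)$.

Let $U_0(u,v)$ be the union of $D(u)$, $D(v)$, and a thin strip in $\Omega$ along $J(u,v)$. We take the strips so thin that they contain no intersection points, avoid every side that their interval avoids, and are disjoint whenever their intervals are disjoint. The set $U_0(u,v)$ has connected interior and meets $\partial\Omega$ in a single arc. So exactly one component of $\Omega\setminus U_0(u,v)$ meets $\partial\Omega$. Call it the {\em outer} component, and call the others {\em holes}.

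Adding the holes to $U_0(u,v)$ produces a cap $U(u,v)$. Indeed, the outer component corresponds to a face of the $2$-connected plane graph formed by $\partial\Omega$, $u$, $v$, and the boundary of the strip, and such a face is bounded by a cycle. Let $P(u,v)$ be the chord bounding $U(u,v)$. Orient it so that $U(u,v)$ is on its left if $u$ and $v$ are red, and on its right if they are blue.

If $w$ is a common neighbor of $u$ and $v$, then the interior of $D(w)$ is connected, avoids $U_0(u,v)$, and extends to $\partial\Omega$ away from $U_0(u,v)$. So it lies in the outer component, and the touchings $uw$ and $vw$ lie on $P(u,v)$. We let $\sigma(u,v)$ list all these touchings in their order along $P(u,v)$.

\medskip
\noindent{\bf Proof of (i).}
Apply $(*)$ to the cap $D(u)$ and the closure of the outer component. These are bounded by $u$ and $P(u,v)$, respectively, and lie on opposite sides of their chords. Do the same for $v$.

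\medskip
\noindent{\bf Proof of (ii).}
Both $z(a)$ and $z(a')$ precede both $z(b)$ and $z(b')$, so $J(a,a')$ and $J(b,b')$ are disjoint. Together with the observations above, this shows that $U_0(a,a')$ and $U_0(b,b')$ have disjoint interiors and meet $\partial\Omega$ in disjoint arcs. Each of the two interiors is connected and extends to $\partial\Omega$, so it lies in the outer component of the other set. It follows that the caps $U(a,a')$ and $U(b,b')$ have disjoint interiors. The four touchings lie on both $P(a,a')$ and $P(b,b')$, and (ii) follows from $(*)$.

\medskip
\noindent{\bf Proof of (iii).}
Suppose that $D(u)$ and $D(v)$ are disjoint. Then $P(u,v)$ consists of an arc of one chord, an arc of the boundary of the strip, and an arc of the other chord. In this case $\sigma(u,v)$ has no inner run.

Otherwise, a path from $z(u)$ to $z(v)$ in $D(u)\cup D(v)$ separates the uncovered part of the strip from the outer component. Hence $P(u,v)\subseteq u\cup v$. Consider an inner run, say on $u$, and let $t$ be its first term. Follow $P(u,v)$ from $t$ in both directions until it first meets $v$. This happens in both directions, because the run is inner. The subarc traced is a lens on $u$, formed with $v$, and it has $t$ in its interior.

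Two runs on $u$ are separated along $P(u,v)$ by a touching that does not lie on $u$, so they give different lenses. Since a lens determines the ordered pair $(u,v)$, all inner runs of all sequences give different lenses.
\qed

\section{Proof of Theorem \ref{monotone}}\label{Sec:Monotone}

The main work is a purely combinatorial lemma. Let $G$ be a bipartite graph whose edges are linearly ordered. A {\em link} between two vertices $u$ and $v$ is a path $uwv$ with two edges. Its {\em span} is the smallest interval of the order that contains both edges. Let $\nu(u,v)$ be the largest number of links between $u$ and $v$ with pairwise disjoint spans.

\begin{lemma}\label{links}
If $G$ has at most $N$ vertices and $M\ge N^{3/2}$ edges, where $N\ge2$, then
$$\sum_{\{u,v\}}\nu(u,v)\ge\frac{M\ln(N/2)}{400}.$$
\end{lemma}

We define a charging rule in Section~\ref{Sub:Rule}, and estimate the charge sent and received in Sections~\ref{Sub:Sent} and~\ref{Sub:Received}. Lemma~\ref{links} and Theorem~\ref{monotone} are deduced in Section~\ref{Sub:Wrap2}.

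\subsection{The charging rule}\label{Sub:Rule}

Number the edges $0,\dots,M-1$ in their order. Put $K=\lceil\log M\rceil\le2\log N+1$ and $\lambda=2^{1/8}$. For $0\le i\le K$, a {\em block} of {\em height} $i$ is an interval $[j2^i,(j+1)2^i)\subseteq[0,2^K)$, with $j$ an integer. A block {\em contains} a link if it contains both of its edges. It {\em splits} the pair $\{u,v\}$ if each of its two halves contains a link between $u$ and $v$.

Let $\pi$ be a link between $u$ and $v$. Its {\em home} is the smallest block containing it, so the two edges of $\pi$ lie in different halves of its home. We use three quantities.
\begin{itemize}
\item $h(\pi)$ is the height of the home of $\pi$.
\item $H(\pi)$ is the smallest height of a block that properly contains the home of $\pi$ and splits $\{u,v\}$. If there is no such block, then $H(\pi)=K+1$.
\item $\mu(\pi)$ is the size of the {\em class} of $\pi$. This class consists of the links between $u$ and $v$ that have the same home as $\pi$, and whose edge at $u$ lies in the same half of the home as the edge of $\pi$ at $u$.
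\end{itemize}

\noindent{\bf Charging rule.} Every link $\pi$ sends a charge of $\lambda^{h(\pi)-H(\pi)}/\mu(\pi)$ to each of its two edges.

\subsection{Total charge sent}\label{Sub:Sent}

\begin{claim}\label{sent}
The links between $u$ and $v$ send a total charge of at most $8\nu(u,v)/(\lambda-1)$.
\end{claim}

\proof
We may assume that there is such a link. The blocks that contain a link between $u$ and $v$ form a rooted tree under inclusion. Its leaves are pairwise disjoint blocks, so there are at most $\nu(u,v)$ of them. The nodes with two children are exactly the blocks that split $\{u,v\}$. Deleting the tree edges from these nodes to their children leaves fewer than $2\nu(u,v)$ paths.

For the links whose homes lie on one such path, $H(\pi)$ is one more than the height of the top of the path. So $H(\pi)-h(\pi)$ is a positive integer, and it takes different values for different homes on the path. Each block is the home of at most two classes, and each class sends a total charge of $2\lambda^{h(\pi)-H(\pi)}$. The path thus accounts for a charge of at most $4\sum_{j\ge1}\lambda^{-j}=4/(\lambda-1)$.
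\qed

\subsection{Total charge received}\label{Sub:Received}

\begin{claim}\label{received}
Every edge $e$ receives a total charge of at least $\ln D-(K+1)\ln\lambda$, where $D$ is the degree of either endpoint of $e$.
\end{claim}

\proof
For $0\le j\le K+1$, let $s_j-1$ be the number of links $\pi$ through $e$ with $H(\pi)\le j$. Then $s_0=1$ and $s_{K+1}\ge D$. We first show that every link $\pi$ through $e$ satisfies
\begin{equation}\label{supply}
\mu(\pi)\le s_{h(\pi)}.
\end{equation}
Write $\pi=uwv$ with $e=uw$, and let $uw'v$ be another link in its class. The edges $uw$ and $uw'$ lie in one half of the home of $\pi$, while $vw$ and $vw'$ lie in the other. So this block splits $\{w,w'\}$. The link $\pi'=wuw'$ passes through $e$ and is contained in one of the halves, whence $H(\pi')\le h(\pi)$. The $\mu(\pi)-1$ choices of $w'$ give different links $\pi'$, which proves (\ref{supply}).

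Now put $m_j=\max_{0\le i\le j}\lambda^{j-i}s_i$. Then $m_0=1$ and $m_j=\max\{\lambda m_{j-1},s_j\}$. Since $\lambda m_{j-1}\ge s_{j-1}$, it follows that
\begin{equation}\label{step}
s_j-s_{j-1}\ge m_j-\lambda m_{j-1}.
\end{equation}
Let $\pi$ be a link through $e$ with $H(\pi)=j$. Then $h(\pi)\le j-1$, and (\ref{supply}) gives $\mu(\pi)\le\lambda^{h(\pi)-j+1}m_{j-1}$. Hence $\pi$ sends at least $1/(\lambda m_{j-1})$ to $e$. There are $s_j-s_{j-1}$ such links. By (\ref{step}) and the inequality $x-1\ge\ln x$, the charge received by $e$ is at least
$$\sum_{j=1}^{K+1}\left(\frac{m_j}{\lambda m_{j-1}}-1\right)\ge\sum_{j=1}^{K+1}\ln\frac{m_j}{\lambda m_{j-1}}=\ln m_{K+1}-(K+1)\ln\lambda.$$
Finally, $m_{K+1}\ge s_{K+1}\ge D$.
\qed

\subsection{Wrapping up the proof of Theorem \ref{monotone}}\label{Sub:Wrap2}

\noindent{\em Proof of Lemma~\ref{links}:}
Apply Claim~\ref{received} to every edge, using its endpoint in one fixed vertex class of $G$. By the convexity of $x\ln x$, the terms $\ln D$ add up to at least $M\ln(M/N)\ge\frac12M\ln N$. Also, $(K+1)\ln\lambda\le\frac14\ln(2N)$. The total charge received is therefore at least $\frac14M\ln(N/2)$. Comparing this with Claim~\ref{sent} proves the lemma, as $(\lambda-1)/32>1/400$.
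\qed

\noindent{\em Proof of Theorem~\ref{monotone}:}
Put $d=|T|/n$ and $\alpha=|X|/|T|\ge1$. We may assume that $d$ is large and $\alpha\le\log d$. Apply Lemma~\ref{cluster} with $k=\lceil\sqrt d\,\rceil$, which is allowed because $|X|\ge|T|\ge d^2$. The number of exceptional points is $O(\alpha|T|/k+|T|k/d)$, and this is at most $|T|/2$. So some cluster contains $\Omega(k^2/\alpha)$ touchings that are interior to both of their arcs. This cluster has $O(k^2)$ intersection points and at most $N=\lceil ck\rceil$ arcs, for an absolute constant $c\ge1$.

Of two arcs forming such a touching, one lies strictly below the other throughout their common $x$-range, except at the touching. Color the arcs red and blue at random, and retain the touchings in which the lower arc is red and the upper arc is blue. For some coloring, at least a quarter of the touchings are retained. They form a bipartite graph with $M=\Omega(k^2/\alpha)$ edges, so $M\ge N^{3/2}$ for large $d$. Order the edges by their $x$-coordinates, breaking ties arbitrarily.

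We claim that any two arcs $u,v$ of the same color satisfy
\begin{equation}\label{alternate}
\nu(u,v)\le|u\cap v|+8.
\end{equation}
Suppose that they are red; the blue case is symmetric. The two touchings of a link $uwv$ are distinct points of $w$, so their $x$-coordinates bound a nondegenerate closed interval. Links with disjoint spans give intervals with disjoint interiors. At most eight of these intervals contain the $x$-coordinate of an endpoint of $u$ or $v$. Over each of the others, both $u$ and $v$ are defined. At one end of such an interval $u$ touches $w$, and so lies strictly above $v$. At the other end $v$ touches $w$, and so lies strictly above $u$. Thus $u$ and $v$ meet over the interior of the interval, and (\ref{alternate}) follows.

Summing (\ref{alternate}) over all pairs and applying Lemma~\ref{links}, we obtain
$$\Omega\left(\frac{k^2\log k}{\alpha}\right)\le\sum_{\{u,v\}}\nu(u,v)\le O(k^2)+8\binom N2=O(k^2).$$
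Hence $\alpha=\Omega(\log k)=\Omega(\log d)$.
\qed

\end{document}
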